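\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[numbers]{natbib}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mpprd}{\mathcal{P}_p(\R^d)}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Rem}[Theorem]{Remark}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Prop}[Theorem]{Proposition}

\title[Distortion exponent larger than one half]{Non-universal metric spaces have distortion exponent larger than one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A metric space either contains almost isometric copies of all finite metric spaces, or forces a distortion of order at least $(\log n)^\alpha$ on some $n$-point spaces. The metric cotype dichotomy problem asks whether $\alpha>0$ can be chosen independently of the space. We prove that $\alpha=1/2$ is admissible and is never the true exponent: every space of the second kind has an exponent strictly larger than $1/2$. The proof views the averaged increments of a Lipschitz map as functions on a space of measures, and uses both the vertical and the horizontal geometry of that space. For $1<p\le2$, the Wasserstein space $\mpprd$ has exponent at least $1-1/(2p)$, which answers negatively a question of Andoni, Naor and Neiman.
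\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\subsection*{General introduction}
For a metric space $Y$, let $D_n(Y)$ be the least distortion with which all $n$-point metric spaces embed into $Y$. Bourgain \citep{bourgain} proved that $D_n(\ell_2)=O(\log n)$, and this is sharp \citep{llr}. We call $Y$ universal if $D_n(Y)=1$ for all $n$. Answering a question of Arora et al.\ \citep{alnrrv}, Mendel and Naor \citep{mn} showed that every other space satisfies $D_n(Y)\ge c(\log n)^\alpha$ for some $c,\alpha>0$. Their exponent depends on $Y$ and can be arbitrarily small. The metric cotype dichotomy problem asks whether one positive exponent serves for all $Y$; see \citep{mendel,ann} and Question 10 in \citep{naor}.\\

Our main result, Theorem \ref{thm:main}, is that for every non-universal $Y$ there are $c,\gamma>0$ such that, for large $n$,
$$
D_n(Y)\ge c\left(\frac{\log n}{(\log\log n)^3}\right)^{\frac{1+\gamma}{2}}.
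$$
The problem thus has a positive answer with $\alpha=1/2$. Moreover, the bound $D_n(Y)\le(\log n)^{1/2+o(1)}$ already forces $Y$ to be universal. We do not determine the best universal exponent, which lies in $[1/2,1]$.\\

Our argument can be described in terms of the view developed by Bertucci \citep{bertucci} in his study of the Radon-Nikodym property. Measures can be compared vertically, through their linear structure, or horizontally, by lifting them to random variables. We take this terminology from \citep{bertucci}. The mean square increment of a Lipschitz map in a given direction is a continuous function of the base measure in both geometries. A small thickening of the measure in new directions is negligible horizontally, but not vertically. A translation of a well spread measure is negligible vertically, but not horizontally. Alternating the two operations, we build a set with about $\exp(A^2)$ points on which every Lipschitz map into $Y$ contracts certain directions by a factor $A$ on average.\\

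This accounts for the exponent $1/2$. To go past it, we arrange that the base measure is concentrated at a scale smaller than the contracted increments. The set can then be used as a fibre over a finite group, and the factor $A$ multiplies the gain of a Poincar\'e inequality of $Y$ on that group. When the inequality involves distances up to $A$, the group also has about $\exp(A^2)$ points. The additional gain therefore comes at no cost in the logarithm of the cardinality, up to lower order factors.

\subsection*{Motivations}
Three lines of earlier work lead to this result.

The first concerns the choice of test spaces. The proof in \citep{mn} uses grids in $\ell_\infty^k$, which embed into $\ell_q$ with distortion $k^{1/q}$. Suitable bounded degree expanders give the exponent $1$ for Banach spaces of non-trivial type \citep{lafforgue}. But they have logarithmic diameter, so they embed with distortion $O((\log n)^{1-\theta})$ into any space containing all finite $\theta$-snowflakes. For every $\theta<1$ there are non-universal spaces of this kind \citep{ann}, and even Banach spaces of finite cotype, by a recent theorem of Cheng and Liu \citep{chengliu}. Neither family can give a universal exponent.

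The second concerns Wasserstein spaces. For $1<p\le2$, Andoni, Naor and Neiman \citep{ann} proved that $D_n(\mathcal P_p(\R^3))$ is at least of order $(\log n)^{1-1/p}$, and asked whether this is sharp. Letting $p\to1$, a positive answer would have refuted the existence of a universal exponent. For $p>2$, Zolotov \citep{zolotov} obtained the lower bound $(\log n)^{1/2}$. Theorem \ref{thm:wass} improves both exponents.

The third is linear. By a theorem of Maurey \citep{maurey}, operators from $\ell_\infty$ into a space of finite cotype are $r$-summing for some $r<\infty$. They therefore contract a typical direction of an $A^2$-dimensional Euclidean subspace by a factor of order $A$, however large the cotype is. Section \ref{sec:books} is a metric substitute for this fact. Averaging along a subspace in order to linearize a Lipschitz map is familiar from lower bounds for Lipschitz extension \citep{jl}. In Part \ref{part:ampl}, the gluing of fibres is a variant of the replacement product, used for non-linear Poincar\'e inequalities in \citep{mnsuper}, and the passage to a random quotient is in the spirit of \citep{kn}.

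\subsection*{Organization of the manuscript}
The preliminaries fix the notation and record the two continuity estimates. Part \ref{part:contr} constructs the fibre. Section \ref{sec:cotype} recalls the inequality of Mendel and Naor, Section \ref{sec:books} iterates it, and Section \ref{sec:fibre} adds concentration. Part \ref{part:ampl} contains the gluing (Section \ref{sec:tests}), the main theorem (Section \ref{sec:main}) and explicit exponents (Section \ref{sec:explicit}). Section \ref{sec:ext} discusses extensions and what remains open.

\section*{Preliminaries}
We set $[k]=\{1,\dots,k\}$ and write $\E_i$ for the average over a finite set of indices. The letter $\sigma$ ranges over $\{-1,1\}^k$. On $\R^K$ and $\ell_\infty(I)$, the supremum norm is $\|\cdot\|$ and the canonical basis is $(e_i)$. The Euclidean norm is $|\cdot|$. The translate of a measure $\mu$ by $v$ is $\tau_v\mu$, and $\|\mu-\nu\|_{TV}=\sup_B|\mu(B)-\nu(B)|$.

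\subsection*{Distortion}
For a finite metric space $X$, $c_Y(X)$ is the infimum of $\Lip(f)\Lip(f^{-1})$ over injections $f:X\to Y$, and $D_n(Y)=\sup_{|X|\le n}c_Y(X)$. All the properties of $Y$ used below are invariant under multiplication of $d_Y$ by a constant. We use this freely to normalize Lipschitz constants.

\subsection*{Two geometries}
Let $f$ be a $Y$-valued map on a subset of an abelian group, and let $\mu$ be a finitely supported probability measure. Whenever it is defined, we set
$$
\D_f(\mu,v)=\left(\int d_Y(f(z+v),f(z))^2\,\mu(dz)\right)^{1/2}.
$$
On a finite group, $\D_f(v)$ stands for this quantity with $\mu$ uniform.

\begin{Lemma}\label{lem:two}
Let $f$ be $1$-Lipschitz on a subset of a normed space. Whenever the terms are defined,
\begin{align}
|\D_f(\mu,v)-\D_f(\nu,v)|&\le 2W_2(\mu,\nu),\label{eq:H}\\
|\D_f(\mu,v)-\D_f(\nu,v)|&\le \|v\|\,\|\mu-\nu\|_{TV}^{1/2},\label{eq:V}\\
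|\D_f(\mu,v)-\D_f(\mu,v')|&\le\|v-v'\|,\qquad \D_f(\mu,Mv)\le\sum_{m=0}^{M-1}\D_f(\tau_{mv}\mu,v).\label{eq:T}
\end{align}
\end{Lemma}
\begin{proof}
Lift $\mu$ and $\nu$ to random variables $U$ and $V$. The increments at $U$ and at $V$ differ by at most $2\|U-V\|$, so Minkowski's inequality gives \eqref{eq:H}. The map $\mu\mapsto\D_f(\mu,v)^2$ is linear, with an integrand in $[0,\|v\|^2]$, which gives \eqref{eq:V}. Finally, \eqref{eq:T} is the triangle inequality.
\end{proof}

\subsection*{Two probabilistic facts}
Given $\eps>0$, a family $(g_i)_{i\in I}$ in $\{-1,1\}^K$ is called almost orthogonal if $|\langle g_i,g_j\rangle|\le\eps K$ for $i\neq j$. By Hoeffding's inequality and a union bound, such a family exists if $K\ge5\eps^{-2}\log|I|$. If $(u_i)_{i\in I}$ are disjointly supported vectors in the unit ball of an $\ell_\infty$ space, the linear map
\begin{equation}\label{eq:frame}
\Phi y=\frac1K\sum_{i\in I}\langle g_i,y\rangle u_i
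\end{equation}
then satisfies $\|\Phi y\|\le\|y\|$ and $\|\Phi g_i-u_i\|\le\eps$.

Next, let $\Gamma$ be the probability measure on a multiple of $\Z^K$ with weights proportional to $e^{-\kappa|y|^2/2}$. By Poisson summation, $\sum_ye^{-\kappa|y-b|^2/2}$ is maximal at $b=0$; see \citep{banaszczyk}. Completing the square gives $\int e^{\langle u,y\rangle}\Gamma(dy)\le e^{|u|^2/2\kappa}$. Hence, for $u\ne0$, $t>0$ and $v$ in the lattice,
\begin{equation}\label{eq:gauss}
\Gamma(|\langle u,y\rangle|>t)\le2e^{-\kappa t^2/2|u|^2},\qquad \sum_y\frac{\Gamma(y-v)^2}{\Gamma(y)}=e^{\kappa|v|^2}.
\end{equation}
The last identity follows from $2|y-v|^2-|y|^2=|y-2v|^2-2|v|^2$.

\part{Contracted directions}\label{part:contr}
Throughout this part $Y$ is non-universal. The letter $C$ denotes constants which depend only on $Y$ and may change from line to line. We fix an integer $A\ge12$ and set $\eps=1/A$.

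\section{A cotype inequality}\label{sec:cotype}
Non-universality enters only through the next statement. For elements $a_1,\dots,a_k$ of an abelian group and $x\in\Z^k$, we write $a_x=\sum_cx_ca_c$.

\begin{Prop}\label{prop:base}
There are an integer $k\ge2$, an even integer $\lambda\ge4$ and $\eta\in(0,1)$ with the following property. Let $a_1,\dots,a_k$ belong to an abelian group, let $\mu$ be a finitely supported probability measure on it, and let $f$ be a $Y$-valued map defined on $\supp\mu+\{a_x:\|x\|\le4\lambda\}$. Assume that, for all $z\in\supp\mu$ and $\|x\|,\|x'\|\le4\lambda$,
$$
d_Y(f(z+a_x),f(z+a_{x'}))\le\Delta,\qquad\|\tau_{a_x}\mu-\mu\|_{TV}\le\delta.
$$
Then
$$
\E_{c\in[k]}\D_f(\mu,\lambda a_c)^2\le\eta^2\lambda^2\,\E_\sigma\D_f(\mu,a_\sigma)^2+3\lambda^2\Delta^2\delta.
$$
\end{Prop}
For the uniform measure on a discrete torus, this is due to Mendel and Naor (Section 6 of \citep{mn}). We need almost invariant measures, so a proof is given in the Appendix. The parameters $k,\lambda,\eta$ are fixed for the rest of this part.

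\section{Books}\label{sec:books}
Iterating Proposition \ref{prop:base} $j$ times in $\ell_\infty^{k^j}$ gains a factor $\eta^j$, but requires $k^j$ dimensions. We obtain the same gain, up to an error $C\eps$, in a union of subspaces of much smaller dimension. Each choice of signs opens a new subspace, or page, along the previous one.

Let $K\ge1$ be an integer and set
$$
R=4kA^2K,\qquad M=AR,\qquad Q=\lambda M,\qquad \Box_\rho=\tfrac1Q\Z^K\cap[-\rho,\rho]^K.
$$
Let $\beta$ be the uniform measure on $\Box_R$. Comparing the coordinates one at a time gives
\begin{equation}\label{eq:folner}
\|\tau_v\beta-\beta\|_{TV}\le\frac{K\|v\|}{2R}\le\eps^2\qquad\text{for } v\in\Box_{4k}.
\end{equation}

\begin{Prop}\label{prop:book}
Let $j\ge0$, and assume that $\{-1,1\}^K$ contains an almost orthogonal family of size $k^j$. Let $E=\ell_\infty(I)$ with $I$ finite, and let $\Phi:\R^K\to E$ be linear with $\|\Phi y\|\le\|y\|$. For $i\in[k]^j$, let $g_i\in\{-1,1\}^K$ and let $u_i$ be disjointly supported vectors in the unit ball of $E$, with $\|\Phi g_i-u_i\|\le\eps$.

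Then there is a set $B$ with $\Phi(\Box_{2R})\subset B\subset E$ and $|B|\le(2^k|\Box_{2R}|)^{j+1}$ such that every $f:B\to Y$ satisfies
$$
\left(\E_i\D_f(\Phi_\#\beta,\Phi g_i)^2\right)^{1/2}\le(\eta^j+C\eps)\Lip(f).
$$
The constant $C$ does not depend on $j$.
\end{Prop}
\begin{proof}
We prove the bound $b_j\Lip(f)$ by induction, where $b_0=1$ and $b_j=\eta b_{j-1}+C\eps$. This suffices since $\eta<1$. For $j=0$, take $B=\Phi(\Box_{2R})$.

Let $j\ge1$ and write the indices as $(i,c)\in[k]^{j-1}\times[k]$. Fix an almost orthogonal family $(g'_i)_{i\in[k]^{j-1}}$. For each $\sigma$, set
$$
g_{i,\sigma}=\sum_c\sigma_cg_{(i,c)},\qquad u_{i,\sigma}=\sum_c\sigma_cu_{(i,c)}.
$$
For fixed $\sigma$, the vectors $u_{i,\sigma}$ are disjointly supported and lie in the unit ball. Let $\Phi_\sigma$ be the map \eqref{eq:frame} built from $(g'_i)$ and $(u_{i,\sigma})$. Comparing both terms with $u_{i,\sigma}$, we get
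\begin{equation}\label{eq:close}
\|\Phi g_{i,\sigma}-\Phi_\sigma g'_i\|\le(k+1)\eps.
\end{equation}
The induction hypothesis for $\Phi_\sigma$, $(g'_i)$ and $(u_{i,\sigma})$ provides a set $B_\sigma$, which contains $0$. We define
$$
B=\Phi(\Box_{2R})+\frac1Q\bigcup_\sigma B_\sigma.
$$
This set has the required cardinality, and contains all the points at which $f$ is evaluated below.

Let $f:B\to Y$ be $1$-Lipschitz and put $\mu=\Phi_\#\beta$. For each $i$, apply Proposition \ref{prop:base} to $f\circ\Phi$, $\beta$ and $a_c=g_{(i,c)}/\lambda$. We may take $\Delta=8k$ and, by \eqref{eq:folner}, $\delta=\eps^2$. Averaging over $i$ yields
\begin{equation}\label{eq:round}
\left(\E_{i,c}\D_f(\mu,\Phi g_{(i,c)})^2\right)^{1/2}\le\eta\lambda\left(\E_{i,\sigma}\D_f(\mu,Mv_{i,\sigma})^2\right)^{1/2}+C\eps,
\end{equation}
where $v_{i,\sigma}=\Phi g_{i,\sigma}/Q$ has norm at most $k/Q$.

We now thicken $\mu$ into the page $\sigma$. Let $\mu_\sigma=\mu*(\Phi_\sigma/Q)_\#\beta$, so that $W_2(\mu,\mu_\sigma)\le R/Q$. The horizontal estimate \eqref{eq:H} gives
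$$
\D_f(\mu,Mv_{i,\sigma})\le\D_f(\mu_\sigma,Mv_{i,\sigma})+2R/Q.
$$
For $0\le m<M$, the translate of $\mu_\sigma$ by $mv_{i,\sigma}$ is within $\eps^2$ of $\mu_\sigma$ in total variation, by \eqref{eq:folner}. Hence \eqref{eq:T}, the vertical estimate \eqref{eq:V} and \eqref{eq:close} give
$$
\D_f(\mu_\sigma,Mv_{i,\sigma})\le M\left(\D_f(\mu_\sigma,v_{i,\sigma})+\frac{k\eps}{Q}\right)\le M\left(\D_f(\mu_\sigma,\Phi_\sigma g'_i/Q)+\frac{(2k+1)\eps}Q\right).
$$
Since $Q=\lambda M$ and $R/M=\eps$, we have shown that
\begin{equation}\label{eq:page}
\lambda\D_f(\mu,Mv_{i,\sigma})\le Q\,\D_f(\mu_\sigma,\Phi_\sigma g'_i/Q)+(2k+3)\eps.
\end{equation}
For each $y\in\Box_R$, the map $x\mapsto f(\Phi y+x/Q)$ is $(1/Q)$-Lipschitz on $B_\sigma$. Applying the induction hypothesis to it and averaging over $y$, we obtain
$$
Q^2\,\E_i\D_f(\mu_\sigma,\Phi_\sigma g'_i/Q)^2\le b_{j-1}^2.
$$
Together with \eqref{eq:round}, \eqref{eq:page} and Minkowski's inequality, this closes the induction.
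\end{proof}

\section{A concentrated fibre}\label{sec:fibre}
In Proposition \ref{prop:book}, the base measure is much wider than the increments. The purpose of this section is to reverse this: the same contraction holds for a base measure whose coordinates are small compared with the increments.

\begin{Theorem}\label{thm:fibre}
Let $\Theta$ be a non-empty finite set and $H=\log(A|\Theta|)$. There are a finite set $T$, a finite set $W\subset\ell_\infty(T\times\Theta)$, a probability measure $\mu$ on $W$ and vectors $w_{t,\theta}$ with $\supp\mu+w_{t,\theta}\subset W$, such that:
\begin{enumerate}
\item[(i)] $\log|T|\le CH$ and $\log|W|\le CA^2H^3$;
\item[(ii)] $\|w_{t,\theta}-e_{t,\theta}\|\le\eps$ for all $t,\theta$;
\item[(iii)] $\mu(\{y:\max_\theta|y_{t,\theta}|>1/4\})\le\eps^2$ for all $t$;
\item[(iv)] $\left(\E_t\D_f(\mu,w_{t,\theta})^2\right)^{1/2}\le C\eps\Lip(f)$ for all $\theta$ and all $f:W\to Y$.
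\end{enumerate}
\end{Theorem}

By (ii) and (iii), $\mu$ is nearly singular with respect to each of its translates $\tau_{w_{t,\theta}}\mu$. However, when $T$ is large, a typical point lies on segments in many of these directions, and we can build books on those directions. To group them we use a sorting device familiar from compressed sensing \citep{crt}.

\begin{Lemma}\label{lem:sort}
Let $\rho_1\ge\dots\ge\rho_N\ge0$, and cut $[N]$ into consecutive blocks of the same size $N'$. If $\phi_t\ge0$ and $\sum_{t\in S}\phi_t\le N'b$ for each block $S$, then
$$
\sum_t\rho_t\phi_t\le b\Big(N'\rho_1+\sum_t\rho_t\Big).
$$
\end{Lemma}
\begin{proof}
The left side is at most $b\sum_SN'\max_{t\in S}\rho_t$. For every block but the first, $N'\max_{t\in S}\rho_t$ is at most the sum of $\rho$ over the preceding block.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fibre}]
Let $r$ be the least integer with $\eta^r\le\eps$, and set
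$$
N'=k^r,\qquad h=50\log(4A^2|\Theta|),\qquad N=N'\lceil4N'e^h\rceil,\qquad K=\lceil5A^2\log(N|\Theta|)\rceil.
$$
Then $r,h,\log N\le CH$ and $K\le CA^2H$. Take $T=[N]$ and an almost orthogonal family $(g_{t,\theta})$ in $\{-1,1\}^K$. Let $\Phi$ be the map \eqref{eq:frame} built from this family and the basis $(e_{t,\theta})$. The vectors $w_{t,\theta}=\Phi g_{t,\theta}$ satisfy (ii). We keep the notation $R,Q,\beta$ of Section \ref{sec:books} and put $M'=20R$.

\smallskip
\emph{The measure.} Let $\Gamma$ be the discrete Gaussian measure on $\frac1{M'}\Z^K$ with $\kappa=h/K$. By \eqref{eq:gauss}, the complement of $[-K,K]^K$ has measure at most $2Ke^{-Kh/2}\le1/2$. Let $\mu_0\le2\Gamma$ be the measure $\Gamma$ conditioned on this cube. We define $\mu$ as the law of $\Phi(y+\zeta/M')$, where $y\sim\mu_0$ and $\zeta\sim\beta$ are independent.

We have $\|\Phi\zeta/M'\|\le1/20$. Moreover, \eqref{eq:gauss} with $u=g_{t,\theta}/K$ gives
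$$
\mu_0\left(|(\Phi y)_{t,\theta}|>1/5\right)\le4e^{-h/50}=\eps^2/|\Theta|.
$$
A union bound over $\theta$ proves (iii).

\smallskip
\emph{The set.} Let $\Lambda=\frac1{M'}\Z^K\cap[-K-1,K+1]^K$. For $\theta\in\Theta$, $0\le m<M'$ and $x\in\Lambda$, consider the weights
$$
\rho_t(x)=\mu_0(x-mg_{t,\theta}/M'),\qquad t\in T.
$$
Order $T$ by decreasing weight and cut it into consecutive blocks of size $N'$. Let $\mathcal B$ be the set of all pairs $(S,\theta)$ such that $S$ is a block obtained in this way for some $m$ and $x$. Thus $|\mathcal B|\le|\Theta|M'|\Lambda|N$.

For $(S,\theta)\in\mathcal B$, apply Proposition \ref{prop:book} with $j=r$ to $\Phi$, $(g_{t,\theta})_{t\in S}$ and $(e_{t,\theta})_{t\in S}$. Call $B_{S,\theta}$ the resulting set, and define
$$
W=\Phi(\Lambda)+\frac1{M'}\bigcup_{(S,\theta)\in\mathcal B}B_{S,\theta}.
$$
This set contains $\Phi(x+\zeta/M')$ for all $x\in\Lambda$ and $\zeta\in\Box_{2R}$. In particular, it contains $\supp\mu$ and $\supp\mu+w_{t,\theta}$. Both $\log|\Lambda|$ and $\log|\Box_{2R}|$ are at most $CKH$. Hence $\log|W|\le C(r+1)KH\le CA^2H^3$, which proves (i).

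\smallskip
\emph{The contraction.} Fix $\theta$ and a $1$-Lipschitz map $f:W\to Y$. For $x\in\Lambda$, set
$$
\phi_t(x)=(M')^2\int d_Y\Big(f\big(\Phi x+\tfrac{1}{M'}\Phi(\zeta+g_{t,\theta})\big),f\big(\Phi x+\tfrac1{M'}\Phi\zeta\big)\Big)^2\beta(d\zeta).
$$
Proposition \ref{prop:book}, applied to $z\mapsto f(\Phi x+z/M')$, shows that
\begin{equation}\label{eq:block}
\sum_{t\in S}\phi_t(x)\le N'(C\eps)^2\qquad\text{for } (S,\theta)\in\mathcal B,\ x\in\Lambda.
\end{equation}
Cutting the increment $w_{t,\theta}$ into $M'$ equal steps and using the Cauchy-Schwarz inequality, we find
\begin{equation}\label{eq:chord}
\D_f(\mu,w_{t,\theta})^2\le\frac1{M'}\sum_{m=0}^{M'-1}\sum_{x\in\Lambda}\mu_0(x-mg_{t,\theta}/M')\phi_t(x).
\end{equation}
Fix $m$. By \eqref{eq:block} and Lemma \ref{lem:sort},
$$
\sum_{x\in\Lambda}\sum_t\rho_t(x)\phi_t(x)\le(C\eps)^2\Big(N'\sum_{x\in\Lambda}\max_t\rho_t(x)+N\Big).
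$$
The lattice vectors $v_t=mg_{t,\theta}/M'$ satisfy $\kappa|v_t|^2\le h$. Bounding the maximum by the $\ell_2$ norm, and then using the Cauchy-Schwarz inequality and \eqref{eq:gauss}, we get
$$
\sum_{x\in\Lambda}\max_t\rho_t(x)\le2\left(\sum_t\sum_x\frac{\Gamma(x-v_t)^2}{\Gamma(x)}\right)^{1/2}\le2\sqrt{Ne^h}\le\frac N{N'}.
$$
The average of \eqref{eq:chord} over $t$ is therefore at most $2(C\eps)^2$, which proves (iv).
\end{proof}

\part{Amplification}\label{part:ampl}

\section{Tests and their amplification}\label{sec:tests}
We first name the Poincar\'e inequalities which can be amplified.

\begin{Def}
A test of range $L\in\mathbb N$ consists of a finite family $(s_\theta)_{\theta\in\Theta}$ of non-zero vectors of $\{-1,0,1\}^J$, with $J$ finite, and a random vector $v\in\Z^J$. We require that $v$ is not almost surely zero, and that each of its values is a sum of at most $L$ vectors $\pm s_\theta$. We set
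$$
\|v\|_s=\sup\{\xi(v):\xi\text{ linear},\ |\xi(s_\theta)|\le1\text{ for all }\theta\},
$$
so that $\|v\|\le\|v\|_s\le L$.

The space $Y$ has gain $G$ on the test if, for every finite abelian group $Z$, every homomorphism $\pi:\Z^J\to Z$ and every $f:Z\to Y$,
\begin{equation}\label{eq:test}
G\;\E\,d_Y(f(z+\pi v),f(z))\le\E\|v\|_s\,\left(\E_\theta\D_f(\pi s_\theta)^2\right)^{1/2},
\end{equation}
where $z$ is uniform in $Z$ and independent of $v$.
\end{Def}

\begin{Theorem}\label{thm:ampl}
Let $Y$ be non-universal, with gain $G$ on a test of range $L$. For every integer $A\ge12$, there is a finite metric space $X$ such that
$$
c_Y(X)\ge\frac{GA}C,\qquad\log|X|\le C(A^2+AL)\log^3(A|\Theta|),
$$
where $C$ depends only on $Y$.
\end{Theorem}

We begin with a lemma on quotients, and with the simpler statement in which the factor $A$ is absent.

\begin{Lemma}\label{lem:hash}
Let $b_1,\dots,b_q$ be non-zero vectors of $\{-1,0,1\}^I$, with $I$ finite. Let $\Sigma$ be the set of sums of at most $L$ vectors $\pm b_i$. There are a prime $P\le2(2q+1)^{2L}$ and a homomorphism $\pi:\Z^I\to\Z/P\Z$ which is injective on $\Sigma$.
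\end{Lemma}
\begin{proof}
By Bertrand's postulate, we can choose $P>(2q+1)^{2L}$ in the stated range. Then $P>|\Sigma|^2$ and $P>2L$, so distinct elements of $\Sigma$ are distinct modulo $P$. A uniformly random homomorphism identifies any two of them with probability $1/P$, and a union bound concludes.
\end{proof}

\begin{Prop}\label{prop:easy}
If $Y$ has gain $G$ on a test, then $c_Y(Z)\ge G$ for some finite metric space $Z$. In particular, $Y$ is non-universal if $G>1$.
\end{Prop}
\begin{proof}
Apply Lemma \ref{lem:hash} to the vectors $s_\theta$, and give $Z=\Z/P\Z$ the word metric of the generators $\pi s_\theta$. A word of length at most $L$ representing $\pi v$ also represents $v$. Hence $\pi v$ has length at least $\|v\|_s$, and the claim follows from \eqref{eq:test}.
\end{proof}

To prove the theorem, we replace each point of such a group by a copy of the fibre $W$. A generator will be simulated by a contracted increment in the fibre, followed by a very short edge.

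\begin{proof}[Proof of Theorem \ref{thm:ampl}]
Set $\eps=1/A$, and let $T,W,\mu,w_{t,\theta}$ be given by Theorem \ref{thm:fibre}. We say that $y\in\supp\mu$ is $t$-good if $\max_\theta|y_{t,\theta}|\le1/4$. For $a\in\Z^J$, let $a^t\in(\Z^J)^T$ be the element with $a$ in position $t$ and $0$ elsewhere. By Lemma \ref{lem:hash}, there is a homomorphism $\pi:(\Z^J)^T\to Z=\Z/P\Z$ which is injective on the set $\Sigma$ of sums of at most $AL$ vectors $\pm s_\theta^t$, with $\log P\le CAL\log(A|\Theta|)$.

\smallskip
\emph{The space.} On $X=Z\times W$, we put the following edges:
\begin{enumerate}
\item[(a)] from $(z,y)$ to $(z,y')$, of length $\|y-y'\|$;
\item[(b)] from $(z,y)$ to $(z+\pi s_\theta^t,y)$, of length $1$;
\item[(c)] from $(z,y+w_{t,\theta})$ to $(z+\pi s_\theta^t,y)$, of length $\eps$, whenever $y$ is $t$-good.
\end{enumerate}
This graph is connected because $P$ is prime. We give $X$ the shortest path metric $d_X$. Its cardinality is as claimed.

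\smallskip
\emph{Long distances are preserved.} We show that, for every value of $v$ and all $t,z,y$,
\begin{equation}\label{eq:far}
d_X\big((z,y),(z+\pi v^t,y)\big)\ge\|v\|_s/6.
\end{equation}
Consider a path between these points. We may assume that its length is less than $L$. It then has at most $AL$ edges of types (b) and (c). Lift it, starting from $(0,y)$, to the graph on $(\Z^J)^T\times W$ defined by the same rules without $\pi$. The lift ends at $(a,y)$, where $a\in\Sigma$ and $\pi a=\pi v^t$. Since $v^t\in\Sigma$, we have $a=v^t$.

Let $\xi$ be a linear form with $|\xi(s_\theta)|\le1$ for all $\theta$. Let $\chi:\R\to[0,1]$ be the $3$-Lipschitz function equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$. On the lifted graph, define
$$
U(a,y)=\xi(a_t)+\Psi(y),\qquad\Psi(y)=\max_\theta\,\xi(s_\theta)_+\chi(y_{t,\theta})-\max_\theta\,\xi(s_\theta)_-\chi(y_{t,\theta}).
$$
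Note that $|\Psi(y)-\Psi(y')|\le6\max_\theta|y_{t,\theta}-y'_{t,\theta}|$.

Along any edge, $U$ varies by at most $6$ times the length. This is clear for types (a) and (b). On an edge of type (c) with index $(t',\theta)$ and $t'\ne t$, the term $\xi(a_t)$ is constant, and $\Psi$ varies by at most $6\eps$ by (ii). On an edge of type (c) with index $(t,\theta)$, the point $y$ is $t$-good, so $\Psi(y)=0$. Since $\eps\le1/12$, the coordinate $(t,\theta)$ of $y+w_{t,\theta}$ is at least $2/3$, and its coordinates $(t,\theta')$ with $\theta'\neq\theta$ are at most $1/3$. Hence $\Psi(y+w_{t,\theta})=\xi(s_\theta)$, and $U$ takes the same value at both ends of the edge.

The total variation of $U$ between the endpoints of the lifted path is $\xi(v)$, so its length is at least $\xi(v)/6$. Taking the supremum over $\xi$ proves \eqref{eq:far}.

\smallskip
\emph{Generators are contracted.} Let $f:X\to Y$ satisfy $d_X(x,x')\le d_Y(f(x),f(x'))\le Dd_X(x,x')$. For fixed $t$ and $y$, apply \eqref{eq:test} to $f(\cdot,y)$ and to the homomorphism $a\mapsto\pi a^t$. With \eqref{eq:far}, this gives
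\begin{equation}\label{eq:lower}
(G/6)^2\le\E_{\theta,z}\,d_Y\big(f(z+\pi s_\theta^t,y),f(z,y)\big)^2.
\end{equation}
For $y\in\supp\mu$, we use an edge of type (c) if $y$ is $t$-good, and an edge of type (b) otherwise:
$$
d_Y\big(f(z+\pi s_\theta^t,y),f(z,y)\big)\le d_Y\big(f(z,y+w_{t,\theta}),f(z,y)\big)+\eps D+D\,\mathbf 1_{\{y\text{ is not $t$-good}\}}.
$$
Take $L^2$ norms with $t,\theta,z$ uniform and $y\sim\mu$. Each map $f(z,\cdot)$ is $D$-Lipschitz on $W$, so the first term contributes at most $C\eps D$, by (iv). The last term contributes at most $\eps D$, by (iii). Comparing with \eqref{eq:lower}, we conclude that $G\le C\eps D$.
\end{proof}

\begin{Rem}
Property (iii) is what allows $\Psi$ to be a difference of maxima. Its Lipschitz constant then does not depend on the number of generators on which $\xi$ is large.
\end{Rem}

\section{The dichotomy}\label{sec:main}
\begin{Theorem}\label{thm:main}
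Let $Y$ be a metric space. Either $c_Y(X)=1$ for every finite metric space $X$, or there are $c,\gamma>0$ such that, for all large $n$,
\begin{equation}\label{eq:main}
D_n(Y)\ge c\left(\frac{\log n}{(\log\log n)^3}\right)^{\frac{1+\gamma}2}.
\end{equation}
\end{Theorem}

We prove a version in which $\gamma$ is explicit. The test comes from tensorization, as in the submultiplicativity argument of \citep{mn}.

\begin{Prop}\label{prop:tensor}
Let $k,\lambda\ge2$ be integers with $\lambda$ even, and let $\eta\in(0,1)$. Assume that, for every finite abelian group $Z$, all $a_1,\dots,a_k\in Z$ and all $f:Z\to Y$,
\begin{equation}\label{eq:MN}
\E_c\D_f(\lambda a_c)^2\le\eta^2\lambda^2\,\E_\sigma\D_f(a_\sigma)^2.
\end{equation}
Then \eqref{eq:main} holds with $\gamma=\log(1/\eta)/\log\lambda$.
\end{Prop}
\begin{proof}
For $j\ge1$, let $J=[k]^j$ and $\Theta=(\{-1,1\}^k)^j$. For $\theta=(\sigma^1,\dots,\sigma^j)$, let $s_\theta=\sigma^1\otimes\dots\otimes\sigma^j$. Let $v=\lambda^je_i$, with $i$ uniform in $J$. Since $\lambda$ is even, each vector $\lambda e_c\in\Z^k$ is a sum of $\lambda$ sign vectors. Taking tensor products, $v$ is a sum of $\lambda^j$ vectors $s_\theta$. We thus have a test of range $\lambda^j$, with $\|v\|_s=\lambda^j$.

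Applying \eqref{eq:MN} to each of the $j$ indices in turn gives
$$
\E_i\D_f(\lambda^j\pi e_i)^2\le(\eta\lambda)^{2j}\,\E_\theta\D_f(\pi s_\theta)^2.
$$
Hence $Y$ has gain $\eta^{-j}=\lambda^{j\gamma}$ on this test, and it is non-universal by Proposition \ref{prop:easy}.

For large $j$, apply Theorem \ref{thm:ampl} with $A=L=\lambda^j$. Since $\log|\Theta|\le C\log A$, we obtain a space $X$ with
$$
c_Y(X)\ge A^{1+\gamma}/C,\qquad\log|X|\le CA^2\log^3A.
$$
Given $n$, take the largest $j$ for which the last bound is at most $\log n$. Consecutive values of $A$ have ratio $\lambda$, so $A^2\ge c\log n/(\log\log n)^3$. This proves \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $Y$ is non-universal, Proposition \ref{prop:base} with $\mu$ uniform and $\delta=0$ gives \eqref{eq:MN}.
\end{proof}

\section{Explicit exponents}\label{sec:explicit}
\subsection{Wasserstein spaces}
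\begin{Theorem}\label{thm:wass}
Let $p\in(1,\infty)$, $d\ge1$ and $\bar p=\min(p,2)$. There is $c>0$ such that, for all large $n$,
$$
D_n(\mpprd)\ge c\left(\frac{\log n}{(\log\log n)^3}\right)^{1-\frac1{2\bar p}}.
$$
The same bound holds for every metric space of Markov type $\bar p$.
\end{Theorem}
Recall from \citep{ball} that $Y$ has Markov type $p$ with constant $\mathsf M$ if
$$
\E\,d_Y(f(Z_t),f(Z_0))^p\le\mathsf M^p\,t\;\E\,d_Y(f(Z_1),f(Z_0))^p
$$
for every finite stationary reversible Markov chain $(Z_t)$, every $Y$-valued map $f$ on its states and every $t\ge1$. The next lemma is known \citep{ann,zolotov}. We recall its proof, which is a horizontal lift.

\begin{Lemma}\label{lem:lift}
For $1<p\le2$, the space $\mpprd$ has Markov type $p$ with constant $1$.
\end{Lemma}
\begin{proof}
For states $a,b$, choose an optimal coupling $\varpi_{ab}$ of $f(a)$ and $f(b)$, in such a way that $\varpi_{ba}$ is its transpose. Draw $X_0$ from $f(Z_0)$, and draw $X_{t+1}$ from the disintegration of $\varpi_{Z_tZ_{t+1}}$ given $X_t$. Then $(Z_t,X_t)$ is a stationary reversible Markov chain. Conditionally on the whole path of $Z$, the law of $X_t$ is $f(Z_t)$. Hence
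$$
\E\,W_p(f(Z_t),f(Z_0))^p\le\E|X_t-X_0|^p,
$$
with equality for $t=1$. By Schoenberg's theorem \citep{schoenberg}, $|x-y|^p$ is the square of a Hilbertian distance. The spectral theorem, together with $1-u^t\le t(1-u)$ on $[-1,1]$, then gives $\E|X_t-X_0|^p\le t\,\E|X_1-X_0|^p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:wass}]
For $p>2$, Zolotov \citep{zolotov} proved that $\mpprd$ has Markov type $2$. With Lemma \ref{lem:lift}, it remains to treat a space $Y$ of Markov type $\bar p\in(1,2]$, with constant $\mathsf M$.

Let $L\ge12$, $J=\Theta=[L^2]$ and $s_\theta=e_\theta$. Let $v$ be the sum of $L$ independent vectors, each uniform among the $\pm e_\theta$. Here $\|\cdot\|_s$ is the $\ell_1$ norm. Each step uses a coordinate that no other step uses with probability at least $1-1/L$, so $\E\|v\|_s\ge L/2$.

Markov type, applied to the random walk on $Z$ with steps $\pm\pi e_\theta$, and Jensen's inequality give
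$$
\E\,d_Y(f(z+\pi v),f(z))\le\mathsf ML^{1/\bar p}\left(\E_\theta\D_f(\pi e_\theta)^2\right)^{1/2}.
$$
So $Y$ has gain $L^{1-1/\bar p}/(2\mathsf M)$, and it is non-universal by Proposition \ref{prop:easy}. Theorem \ref{thm:ampl} with $A=L$ yields a space $X$ with $c_Y(X)\ge L^{2-1/\bar p}/C$ and $\log|X|\le CL^2\log^3L$. We choose $L$ in terms of $n$ as before.
\end{proof}

Since $1-\frac1{2p}>1-\frac1p$, the bound $D_n(\mathcal P_p(\R^3))=O((\log n)^{1-1/p})$ asked about in \citep{ann} fails for every $p\in(1,2]$.

\subsection{Banach spaces of finite cotype}
A Banach space $Y$ has cotype $q\in[2,\infty)$ with constant $C_q$ if $(\sum_c\|y_c\|_Y^q)^{1/q}\le C_q(\E_\sigma\|\sum_c\sigma_cy_c\|_Y^2)^{1/2}$ for all finite families $(y_c)$.

\begin{Theorem}
If a Banach space $Y$ has cotype $q$, then $D_n(Y)\ge(\log n)^\alpha$ for every $\alpha<\frac12+\frac1{6q+2}$ and all large $n$.
\end{Theorem}
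\begin{proof}
We check \eqref{eq:MN} by a simple form of the smoothing argument of \citep{mn}. Norms are taken in $L^2(Z;Y)$. Let $\mathcal E^2=\E_\sigma\D_f(a_\sigma)^2$, and let $T_c$ be the translation by $2a_c$. We can write $2a_c=a_\sigma+a_{\sigma'}$, where $\sigma$ and $\sigma'$ are both uniform among the signs with $c$-th coordinate $1$. Hence $\|(T_c-1)f\|_2\le2\mathcal E$.

Define $F=\prod_c\big(k^{-2}\sum_{0\le m<k^2}T_c^m\big)f$. Then, for all $c,c'\in[k]$,
$$
\|F-f\|_2\le k^3\mathcal E,\qquad\|(T_{c'}-1)(T_c-1)F\|_2\le4\mathcal E/k^2.
$$
By telescoping, $\prod_cT_c^{\sigma_c}-1$ differs from $\sum_c\sigma_c(T_c-1)$ by a sum of at most $k^2$ translates of operators $\pm(T_{c'}-1)(T_c-1)$. Also, $\|(\prod_cT_c^{\sigma_c}-1)F\|_2\le2\D_f(a_\sigma)$. Therefore
$$
\E_\sigma\Big\|\sum_c\sigma_c(T_c-1)F\Big\|_2^2\le(6\mathcal E)^2.
$$
Cotype, applied at each point of $Z$, gives $(\E_c\|(T_c-1)F\|_2^2)^{1/2}\le6C_qk^{-1/q}\mathcal E$. For even $\lambda$, it follows that
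$$
\left(\E_c\D_f(\lambda a_c)^2\right)^{1/2}\le(2k^3+3C_q\lambda k^{-1/q})\mathcal E.
$$
Let $\lambda$ be the least even integer which is at least $k^{3+1/q}$. For large $k$, \eqref{eq:MN} then holds with $\eta=(2+3C_q)k^{-1/q}<1$. As $k\to\infty$, the exponent $\gamma$ of Proposition \ref{prop:tensor} tends to $1/(3q+1)$.
\end{proof}

\section{Extensions}\label{sec:ext}
\subsection*{Classes of spaces}
The dichotomy of \citep{mn} is stated for a class $\mathcal F$ of metric spaces, with $c_{\mathcal F}(X)=\inf_{Y\in\mathcal F}c_Y(X)$. Theorem \ref{thm:main} holds in that form too. Indeed, if $c_{\mathcal F}(X)>1$ for some finite $X$, then the argument by contradiction in the Appendix allows $Y$ to vary in $\mathcal F$. It thus gives the same $k,\lambda,\eta$ for the whole class, and our constructions and constants depend on $Y$ only through these parameters.

\subsection*{What remains open}
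Our exponent $(1+\gamma)/2$ is larger than $1/2$ for each space, but we have no uniform lower bound on $\gamma$. The limitation is the term $AL$ in Theorem \ref{thm:ampl}. It counts the short edges which a path of length $L$ can use, and it restricts us to tests of range about $A$. We do not know whether some non-universal space satisfies $D_n(Y)=O((\log n)^\alpha)$ with $\alpha<1$, as asked in \citep{mendel}. Theorem \ref{thm:main} excludes every $\alpha\le1/2$.

\appendix
\section{Standard proofs}
\noindent\textbf{Proof of Proposition \ref{prop:base}.}
We follow the near-equality argument of Section 6 of \citep{mn}. Every finite metric space embeds into a grid $\{0,\dots,m\}^k\subset\ell_\infty^k$ with distortion arbitrarily close to $1$. Since $Y$ is non-universal, we can fix $k\ge2$ and $m\ge1$ with $c_Y(\{0,\dots,m\}^k)>1$. Set $\lambda=4m$.

A ray in direction $c$ is a sequence $\mathsf r=(x_0,\dots,x_\lambda)$ in $\Z^k$ whose steps belong to $\{-1,1\}^k$, with $\|x_0\|\le3\lambda$ and $x_\lambda=x_0+\lambda e_c$. Let $g$ be a map from $\Z^k\cap[-4\lambda,4\lambda]^k$ to $Y$. Write $d_i=d_Y(g(x_i),g(x_{i-1}))$ and $d_*=d_Y(g(x_\lambda),g(x_0))$, and define the defect
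\begin{equation}\label{eq:defect}
\operatorname{def}_g(\mathsf r)=\lambda\sum_id_i^2-d_*^2=\sum_{i<i'}(d_i-d_{i'})^2+\Big(\big(\textstyle\sum_id_i\big)^2-d_*^2\Big).
\end{equation}
Both terms on the right are non-negative. We claim that there is $c_0\in(0,1]$ such that, for all $g$,
\begin{equation}\label{eq:claim}
\E_{\mathsf r}\operatorname{def}_g(\mathsf r)\ge c_0\,\E_\sigma\,d_Y(g(\sigma),g(0))^2.
\end{equation}

Suppose not. Then there is a sequence of maps $g$ such that, after rescaling the metric, $\E_\sigma d_Y(g(\sigma),g(0))^2=1$ and all the defects tend to $0$. By \eqref{eq:defect}, along every ray the $d_i$ are equal up to $o(1)$, and $d_*=\sum_id_i+o(1)$.

Let $V$ be the set of points of $\Z^k\cap[-2\lambda,2\lambda]^k$ whose coordinates all have the same parity. Any two distinct edges $\{x,x+\sigma\}$ and $\{x,x+\sigma'\}$ with $x\in V$ lie on a common ray. Indeed, after exchanging them, we have $\sigma_c=-1$ and $\sigma'_c=1$ for some $c$. It then suffices to start at $x+\sigma$ and to repeat $m$ times the four steps
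$$
-\sigma,\qquad\sigma',\qquad2e_c+\sigma,\qquad2e_c-\sigma'.
$$
Since $V$ is connected by such edges, the images of all these edges have length $1+o(1)$.

Two points $x,y\in V$ with even coordinates are joined in $V$ by $\|x-y\|$ edges, so $d_Y(g(x),g(y))\le\|x-y\|+o(1)$. Now take distinct $x,y\in\{0,2,\dots,2m\}^k$. After exchanging them, $\|x-y\|=y_c-x_c\le\lambda/2$ for some $c$, and then $\|x+\lambda e_c-y\|=\lambda-\|x-y\|$. A ray from $x$ stays in $V$, so $d_Y(g(x),g(x+\lambda e_c))=\lambda+o(1)$. The triangle inequality gives $d_Y(g(x),g(y))\ge\|x-y\|-o(1)$. Thus $g$ embeds the grid with distortion tending to $1$, a contradiction. This proves \eqref{eq:claim}.

Now apply \eqref{eq:claim} to $g(x)=f(z+a_x)$ and integrate with respect to $\mu(dz)$. Write $\mathcal E^2=\E_\sigma\D_f(\mu,a_\sigma)^2$. Moving the base point of a squared increment from $z+a_x$ to $z$ changes its integral by at most $\Delta^2\delta$. For the same reason, $\D_f(\mu,a_\sigma)^2$ and $\D_f(\mu,a_{-\sigma})^2$ differ by at most $\Delta^2\delta$. The direction $c$ of a uniformly chosen ray is uniform and, given $c$, each step is uniform on $\{\sigma:\sigma_c=1\}$. Therefore
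$$
c_0\,\mathcal E^2\le\lambda^2(\mathcal E^2+2\Delta^2\delta)-\E_c\D_f(\mu,\lambda a_c)^2+\Delta^2\delta.
$$
This is the required inequality, with $\eta^2=1-c_0/\lambda^2$. \qed

\end{document}
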